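\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Db}{\underline D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}

\title[Weak cosmic censorship in $n\ge4$ spatial dimensions]{Weak cosmic censorship for the spherically symmetric Einstein--scalar field system in $n\ge 4$ spatial dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove weak cosmic censorship for the spherically symmetric Einstein--massless scalar field system in every spatial dimension $n\ge4$. The smooth, asymptotically flat data whose development has a complete future null infinity contain a set that is open and dense in a weighted $C^s$ topology, for $s$ slightly above the scaling exponent $\frac{n-1}2$. In the case $n=3$, treated by Christodoulou \cite{Chr99a}, the scaling exponent is at the level of the first derivatives that enter the Hawking mass. For large $n$ it lies many derivatives higher. We close this gap with a pointwise a priori bound, special to $n\ge4$, which shows that first singularities at the center are of type I, and with an $r^p$-weighted estimate valid for solutions of any size. Together they imply that every such singularity has a power-law blueshift, with an exponent bounded below in terms of $n$ alone.
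\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns spherically symmetric solutions, in $1+n$ dimensions, of the Einstein equations coupled to a massless scalar field:
\begin{equation}\label{eq:ES}
\mathrm{Ric}(\mathbf g)=(n-1)\,d\phi\otimes d\phi,\qquad \Box_{\mathbf g}\phi=0 .
\end{equation}
The factor $n-1$ only fixes the unit of $\phi$. Penrose's weak cosmic censorship conjecture \cite{Pen69}, in the form given in \cite{Chr99b}, asserts that generic asymptotically flat data have a development with complete future null infinity. For \eqref{eq:ES} in spherical symmetry it was proved by Christodoulou \cite{Chr99a} when $n=3$. Cicortas \cite{Cic26} recently proved it when $n=2$, with a negative cosmological constant. To our knowledge it has been open for every $n\ge4$, and we prove it in all these dimensions.

The data consist of a smooth function $\phi_0(r)$ on an outgoing light cone, where $r$ is the area radius. The choice of topology matters. An incoming shell of width $h$ is amplified by a factor $h^{-(n-1)/2}$ as it focuses at the center, so the scale-critical H\"older exponent is $\frac{n-1}2$. Below this exponent a small perturbation can collapse on its own, whatever the background. We work above it, where regular regions of spacetime are stable and any instability must come from the singularity itself.

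\begin{theorem}[Informal version]\label{thm:rough}
Let $n\ge4$. There is $\gamma=\gamma(n)>0$ such that the following hold for smooth, spherically symmetric, asymptotically flat data for \eqref{eq:ES}.
\begin{enumerate}
\item In the past of a first singularity at the center, $r\p_r\phi$ is bounded by a constant depending only on $n$. The blueshift along the past light cone of the singularity grows at least like $r^{-\gamma}$.
\item If $\frac{n-1}2<s<\frac{n-1}2+\gamma$, the data with complete future null infinity contain a set that is open and dense in a weighted $C^s$ topology.
\end{enumerate}
\end{theorem}

The precise statements are Propositions~\ref{prop:bounds} and \ref{prop:blue} and Theorem~\ref{thm:main}. The exponent $\gamma$ comes from a compactness argument and is not explicit. We make no claim about the $C^\infty$ topology or about the interior of black holes.

\subsection{Scheme of the proof and difficulties in higher dimensions}

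\subsubsection{Scheme of the proof}
As in \cite{Chr99a}, we show that a singularity has a large blueshift, and that the blueshift turns a perturbation placed just outside its past light cone into a trapped sphere. Below, $m$ is the Hawking mass and $\mu=m/r^{n-2}$, so that $\mu>1$ on trapped spheres.

\begin{enumerate}
\item \emph{A pointwise bound.} In null coordinates, $\p_u\p_vm$ is a square minus an explicit term, and this term is integrable up to the center when $n\ge4$. Hence $r\p_r\phi$ and $(1-\mu)^{-1}$ are bounded by universal constants on every light ray that reaches a regular center.
\item \emph{Mass does not stay at the center.} Smallness of $\mu$ on one sphere does not exclude a very small lump with $\mu\sim1$ inside it. An $r^p$-weighted estimate shows that such a lump cannot be long-lived.
\item \emph{Regularity when the blueshift is weak.} Suppose that $\mu$ is small on average along an ingoing ray. Commuting with $\p_r^{\,n+1}$ shows that the incoming radiation near the ray is smooth and small. By the previous step the solution is then close to a free wave, and a Campanato-type iteration shows that the ray ends at a regular point.
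\item \emph{Instability.} Two data that agree up to the singular cone, and that form no trapped spheres, must agree there to order $\frac{n-1}2+\gamma$. A small smooth bump violates this.
\item \emph{Openness.} An operator of order $\frac{n-1}2$ turns the wave equation into a transport equation. This gives Cauchy stability in $C^s$ for $s$ just above $\frac{n-1}2$.
\end{enumerate}

\subsubsection{The range of the $r^p$ weights}
In a strong field, the multiplier $r^p\p_r$ has a positive bulk term only for large $p$. A useful estimate needs $p=1$ at large radii. With no lower order correction the bulk term is positive in flat space only for $p>n-1$, and this range moves away from $p=1$ as $n$ grows. We build the correction from the potential $\int_0^r\rho^{n-1}\p_r\phi\,d\rho$ and add a term of Hardy type. The bulk term is then positive for all $1\le p\le n$, so $p$ can be lowered slowly from one regime to the other.

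\subsection{Prior works}
For $n=3$, Christodoulou developed the theory in Bondi coordinates \cite{Chr86}, a criterion for the formation of trapped spheres \cite{Chr91}, and a theory of solutions of bounded variation \cite{Chr93}. He constructed naked singularities \cite{Chr94} and proved that they are non-generic in the scale-invariant class \cite{Chr99a}. Liu and Li \cite{LL18} gave a proof of the instability by a priori estimates, and An and Tan \cite{AT24} treated a charged field. The self-similar examples of \cite{Chr94} are unstable below a threshold H\"older exponent (see \cite{LL26} and the references there). For small values of their parameter they are stable under sufficiently regular perturbations \cite{SZ26,Zhe26}.

For $n=2$, Cicortas \cite{Cic26} proved a mass gap, which forces a strong blueshift and gives an open and dense set in every $C^k$, $k\ge2$. We use the same notion of genericity. Our Section~\ref{sec:inst} follows the pattern of \cite{Chr91,Chr99a,Cic26}: the absence of trapped spheres bounds the mass in a thin strip, and two solutions are compared in that strip.

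For $n\ge4$, Langfelder and Mann \cite{LM05} extended work of Dafermos on spacetimes that already contain a trapped sphere; compare \cite{Daf05}. Global dispersive solutions are studied in \cite{WAG23}. Numerical work \cite{GCD99,SO05} finds self-similar critical collapse from smooth data, which indicates that genericity cannot be dropped. Outside spherical symmetry, simulations suggest that the conjecture fails in higher dimensions \cite{FKT16}.

Two of our tools have direct precedents. For odd $n$, the transported variable of Appendix~\ref{app:P} is that of Garfinkle, Cutler and Duncan \cite{GCD99}. Hierarchies of $r^p$-weighted estimates go back to Dafermos and Rodnianski \cite{DR10}. The device of widening the range of $p$ by means of a weighted derivative $r^q\p_r$ and Hardy's inequality is used at null infinity in \cite{AAG18,Tan24}.

\subsection{Outline of the paper}
Section~\ref{sec:setup} records the equations. In Section~\ref{sec:main} we state four propositions, deduce the main theorem from them, and prove the pointwise bounds. Section~\ref{sec:rp} contains the $r^p$-weighted estimate, Section~\ref{sec:blue} the lower bound for the blueshift, and Section~\ref{sec:inst} the instability. The local theory, which is independent of Sections~\ref{sec:rp}--\ref{sec:inst}, is in the appendices.

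\section{Setup of the problem}\label{sec:setup}

\subsection{Notation}
Throughout, $n\ge4$ and
\[
a=\frac{n-1}2,\qquad A=\frac{a^2}{n-3}.
\]
Constants implicit in $\lesssim$ and $O(\cdot)$ depend only on $n$, unless we say otherwise. A \emph{ray} is a radial null curve in the quotient by the rotations. The \emph{center} is the curve $r=0$.

\subsection{Double null coordinates}
Write
\[
\mathbf g=4\kappa\nu\,du\,dv+r^2d\sigma_{\mathbb S^{n-1}},\qquad \nu=\p_ur<0,\qquad \lambda=\p_vr,\qquad\kappa>0,
\]
and set
\[
\mu=1-\frac\lambda\kappa,\qquad m=r^{n-2}\mu,\qquad\theta=r^a\p_v\phi,\qquad\zeta=r^a\p_u\phi .
\]
A sphere is \emph{trapped} if $\lambda<0$ on it. The equations \eqref{eq:ES} reduce to
\begin{equation}\label{eq:null}
\begin{gathered}
\p_vr=\lambda,\qquad \p_vm=\frac{\theta^2}\kappa,\qquad \p_v\nu=\frac{(n-2)\mu\kappa\nu}r,\qquad \p_v\zeta=-\frac{a\nu\theta}r,\\
\p_u\lambda=\frac{(n-2)\mu\kappa\nu}r,\qquad \p_u\kappa=\frac{\kappa\zeta^2}{\nu r^{n-2}},\qquad \p_u\theta=-\frac{a\lambda\zeta}r,
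\end{gathered}
\end{equation}
and they imply
\begin{equation}\label{eq:ray}
\p_um=\frac{(1-\mu)\zeta^2}\nu,\qquad \p_v\Big(\frac{1-\mu}{|\nu|}\Big)=-\frac{\theta^2}{\kappa|\nu|r^{n-2}} .
\end{equation}
Where $r>0$, \eqref{eq:null} is a semilinear Goursat system. Its data are $(r,m,\nu,\zeta)$ on an ingoing ray and $(\lambda,\kappa,\theta)$ on an outgoing ray. Picard iteration and Gronwall's inequality give local existence, uniqueness, persistence of smoothness, and continuous dependence in the uniform norm on compact rectangles.

The data $\phi_0$ are posed on the outgoing cone $C_0=\{u=0\}$. We normalize $v=r$ on $C_0$ and $\nu=-1$ at the center, where $m=0$. From \eqref{eq:null} and \eqref{eq:ray} we read off three facts.
\begin{itemize}
\item[(M1)] We have $m\ge0$, $\p_vm\ge0$ and $\p_u\lambda=\p_v\nu\le0$. Hence $\lambda\le1$ and $\nu\le-1$. Where $\lambda\ge0$, also $\p_um\le0$.
\item[(M2)] If $\lambda>0$ at a point, then $\lambda>0$ in its causal past.
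\item[(M3)] If $\lambda=0$ at a point, then $\p_u\lambda<0$ there. So a development without trapped spheres has $\lambda>0$ everywhere.
\end{itemize}

\subsection{Bondi coordinates and scale-invariant variables}
Where $\lambda>0$ we also use the coordinates $(u,r)$. A dot denotes the derivative in $u$ at fixed $r$, while $\p_u$ is always taken at fixed $v$. Put
\[
\bar g=-\nu,\qquad g=\frac{\bar g}{1-\mu},\qquad D=r\p_r=\frac r\lambda\p_v,\qquad \Db=\frac r\nu\p_u .
\]
Then $\p_uF=\dot F-\bar g\,\p_rF$, and ingoing rays solve $dr/du=-\bar g$. For solutions with a regular center, \eqref{eq:ES} is equivalent to
\begin{equation}\label{eq:Bondi}
Dg=g\,(D\phi)^2,\qquad D\bar g=(n-2)(g-\bar g),\qquad (D+a)\dot\phi=(D+2a)(\bar g\,\p_r\phi),
\end{equation}
with $g=\bar g=1$ at $r=0$; see \cite[Section III]{GCD99}, whose retarded time is our $2u$. The scale-invariant quantities
\[
X=D\phi,\qquad Y=-\Db\phi,\qquad \beta=\frac{(n-2)\mu}{1-\mu}
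\]
satisfy $\theta=r^{a-1}\lambda X$ and $\zeta=r^{a-1}\bar gY$, and
\begin{equation}\label{eq:XY}
\begin{aligned}
D\bar g&=\beta\bar g,& \Db\lambda&=\beta\lambda,\\
Dm&=(1-\mu)r^{n-2}X^2,& \Db m&=(1-\mu)r^{n-2}Y^2,\\
DY&=aX-(a-1+\beta)Y,\qquad& \Db X&=aY-(a-1+\beta)X .
\end{aligned}
\end{equation}
All these equations are invariant under rescaling of lengths, reparametrization of $u$ and $v$, and addition of a constant to $\phi$.

\subsection{The maximal development}
Near the center, \emph{smooth} means smooth in $(u,r)$ up to $r=0$. Such a solution is also smooth as a spacetime. Indeed, in polar-areal coordinates $(t,r)$ the equations determine the Taylor series in $r$ from $\phi(t,0)$ and are invariant under $r\mapsto-r$, so these series are even.

Let $\phi_0\in C^\infty[0,\infty)$. The local theory of Appendix~\ref{app:local} at the center, together with that of \eqref{eq:null} away from it, gives a unique maximal smooth development. Its quotient $\cQ$ is relatively open and contains the causal past of each of its points. Every outgoing ray in $\cQ$ starts at the center. Let $u_*=\sup_\cQ u$.

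An ingoing ray is \emph{regular} if it reaches the center in $\cQ$. The regular rays are those with $v<v_*$, for some $v_*\in(0,\infty]$, and $\lambda>0$ on them by (M2). If $v_*<\infty$, then $u_*\le v_*$ by (M1). In this case we call $(u_*,v_*)$ the \emph{first singularity at the center}, and $\{v=v_*\}$ the \emph{last ray}.

The following extension principle is standard; compare \cite{Daf05,LM05}.

\begin{lemma}\label{lem:ext}
Let $0<u_1<u_*$ and $v_*\le v_2<\infty$. If $\lambda\ge0$ on $\cQ\cap\{u<u_1,\ v\le v_2\}$, then $(u_1,v_2)\in\cQ$.
\end{lemma}

\begin{proof}
Choose a regular ray $v_1$ with $r(u_1,v_1)>0$. On $\cQ\cap([0,u_1)\times[v_1,v_2])$ we have $r(u_1,v_1)\le r\le v_2$, $0\le\lambda,\mu\le1$ and $0<\kappa\le\kappa(0,v)$. The equation for $\p_v\nu$ bounds $|\log|\nu||$. The equations for $\theta$ and $\zeta$ are then linear with bounded coefficients, so $\theta$ and $\zeta$ are bounded. Finally, the equation for $\p_u\kappa$ bounds $|\log\kappa|$. The unknowns thus stay in a compact set on which the right side of \eqref{eq:null} is smooth, and the solution extends to a neighborhood of the closed rectangle.
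\end{proof}

In particular, the last ray lies in $\cQ$ for all $u<u_*$. Since $\lambda\le1$, its radius tends to $0$ as $u\to u_*$.

Let $\ell(v)$ be the affine length in $\cQ$ of the ingoing ray $v$, with the affine parameter normalized so that $r$ decreases at unit rate on $C_0$. Thus
\begin{equation}\label{eq:ell}
\ell(v)=\frac1{\kappa(0,v)}\int\kappa\,|dr| .
\end{equation}
We say that \emph{future null infinity is complete} if $\ell(v)\to\infty$ as $v\to\infty$. This is the definition of \cite{Chr99b}, because $\p_u$ is parallel along $C_0$ and, for the data below, $|\nu|$ is bounded above and below on $C_0$.

\section{The main theorem}\label{sec:main}

\subsection{The key propositions}

\begin{proposition}[Universal bounds]\label{prop:bounds}
There is $c_0=c_0(n)>0$ such that, on every regular ray of every smooth solution,
\[
(1-\mu)X^2\le A,\qquad(1-\mu)Y^2\le A,\qquad \mu\le1-c_0 .
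\]
\end{proposition}

By continuity these bounds hold on the last ray too. In particular $\lambda>0$ there. The factor by which incoming radiation is blueshifted is $\lambda^{-1}$.

\begin{proposition}[Power-law blueshift]\label{prop:blue}
There is $\gamma=\gamma(n)\in(0,\frac14]$ with the following property. If $v_*<\infty$, then $\lambda\le Cr^\gamma$ on the last ray, where $C$ depends on the solution.
\end{proposition}

\begin{proposition}[Rigidity in the absence of trapping]\label{prop:rigid}
Let $\phi_0$ be smooth with $v_*<\infty$, and let $\tilde\phi_0$ be smooth and equal to $\phi_0$ on $[0,v_*]$. If neither development contains a trapped sphere, then there is $C$ such that, for all small $h>0$,
\[
\Big(\frac1h\int_{v_*}^{v_*+h}|\tilde\phi_0'-\phi_0'|^2\,dr\Big)^{1/2}\le Ch^{a-1+\gamma}.
\]
\end{proposition}

\begin{proposition}[Cauchy stability]\label{prop:stab}\leavevmode
\begin{enumerate}
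\item Let $a<s\le a+\frac14$, let $\phi_0$ be smooth, and let $0<v_1<v_2<v_*$. Suppose that smooth data $\phi_{0,j}$ converge to $\phi_0$ in $C^s[0,v_2]$. Then the ray $v_1$ is regular for $\phi_{0,j}$ when $j$ is large. Moreover $(r,m,\nu,\zeta)(\cdot,v_1)$ converge uniformly on every interval $[0,u_1]$ with $r(u_1,v_1)>0$.
\item There is $\eps_0=\eps_0(n)>0$ with the following property. Let $(u,v)\in\cQ$ be a point with $\lambda>0$ and $r=R>0$. If $|D^j\phi(u,r)|\le\eps_0(r/R)^{1/4}$ for $0<r\le R$ and $1\le j\le n$, then the ray $v$ is regular.
\end{enumerate}
\end{proposition}

\begin{remark}
The contracting solution $\mathbf g=-dt^2+|t|^{2/n}dx^2$, $\phi=n^{-1/2}\log|t|$, $t<0$, has $\mu=(n-1)^{-2}$ and $\beta=\frac1n$ on the past light cone of $(t,x)=(0,0)$. Cutting off its data outside this cone gives asymptotically flat data for which $\lambda=Cr^{1/n}$ on the last ray. So a power law is the correct form of Proposition~\ref{prop:blue}, and $\gamma\le\frac1n$.
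\end{remark}

\subsection{Precise statement and proof of the main theorem}
For $s>1$ and $N>\frac n2$, let $\mathcal D$ be the normed space of all $\phi_0\in C^\infty[0,\infty)$ with $\phi_0(0)=0$ and
\[
\|\phi_0\|_{\mathcal D}=\|(1+r)^N\phi_0'\|_{C^{s-1}[0,\infty)}<\infty .
\]
Such data have finite mass $m_0=\sup_{C_0}m\le\int_0^\infty r^{n-1}|\phi_0'|^2dr$. Let $\mathcal T\subset\mathcal D$ consist of the data whose development contains a trapped sphere. Let $\mathcal R\subset\mathcal D$ consist of those with $v_*=\infty$, whose development has no singularity.

\begin{theorem}\label{thm:main}
Let $n\ge4$, $N>\frac n2$ and $\frac{n-1}2<s<\frac{n-1}2+\gamma$, with $\gamma$ as in Proposition~\ref{prop:blue}. Then:
\begin{enumerate}
\item every datum in $\mathcal T\cup\mathcal R$ has complete future null infinity;
\item $\mathcal T$ is open in $\mathcal D$;
\item every datum outside $\mathcal R$ is a limit of data in $\mathcal T$ that differ from it by compactly supported functions.
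\end{enumerate}
Hence $\mathcal T\cup\operatorname{int}\mathcal R$ is open and dense, and the data with incomplete future null infinity are nowhere dense in $\mathcal D$.
\end{theorem}

\begin{proof}
\emph{Step 1: Completeness.} This step follows \cite{Daf05}. Let $R_0^{n-2}=2m_0+1$ and $v>R_0$. Along the ray $v$, as long as $r\ge R_0$, (M1) gives $m\le m_0$ and $\mu\le\frac12$. Hence
\[
\kappa\ge\lambda=\exp\Big(-\int\beta\,\frac{|dr|}r\Big)\ge\exp(-2m_0R_0^{2-n})\ge e^{-1},
\]
while $\kappa(0,v)\le2$. If the ray reaches $r=R_0$, then $\ell(v)\ge(v-R_0)/(2e)$ by \eqref{eq:ell}. For data in $\mathcal R$ every ray with $v>R_0$ does so.

Now let $(u_2,v_2)$ be trapped, so that $v_2\ge v_*$, and let $v>\max(v_2,R_0)$. Suppose that $r>R_0$ on the whole ray $v$. Then $\lambda>0$ on the ray and, by (M2), in its past. By Lemma~\ref{lem:ext} the ray cannot end at any $u\le u_2$. So $(u_2,v_2)$ lies in its past, a contradiction. This proves (1).

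\emph{Step 2: Openness.} Let $(u_2,v_2)$ be trapped for $\phi_0$, and let $\phi_{0,j}\to\phi_0$ in $\mathcal D$. Choose a regular ray $v_1$ with $r(u_2,v_1)>0$. By Proposition~\ref{prop:stab}(1), the data for \eqref{eq:null} on the two past sides of $[0,u_2]\times[v_1,v_2]$ converge uniformly. For large $j$ the solution therefore exists on this rectangle and has $\lambda(u_2,v_2)<0$. This proves (2).

\emph{Step 3: Density.} Let $\phi_0\notin\mathcal R$. We may assume $\phi_0\notin\mathcal T$. Fix $s'\in(s,a+\gamma)$ and a nonzero $\chi\in C_c^\infty(0,1)$, and put
\[
\phi_0^h(r)=\phi_0(r)+h^{s'}\chi\Big(\frac{r-v_*}h\Big).
\]
Then $\phi_0^h\to\phi_0$ in $\mathcal D$ as $h\to0$. For $\tilde\phi_0=\phi^h_0$, the left side in Proposition~\ref{prop:rigid} equals $h^{s'-1}\|\chi'\|_{L^2}$. The proof of that proposition shows that its constant $C$, and the range of admissible $h$, depend only on $\phi_0|_{[0,v_*]}$. Since $s'<a+\gamma$, we conclude that $\phi_0^h\in\mathcal T$ for all small $h$. This proves (3).

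Finally, by (3) the open set $\mathcal D\setminus\overline{\mathcal T}$ lies in $\mathcal R$. Its union with $\mathcal T$ is dense.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bounds}}
By \eqref{eq:XY}, $\p_vm=\lambda(1-\mu)r^{n-3}X^2$ and $\Db\log(1-\mu)=\beta-Y^2$. Therefore
\[
\frac{\Db\,\p_vm}{\lambda(1-\mu)r^{n-3}}=(2\beta-Y^2+n-3)X^2+2X\big(aY-(a-1+\beta)X\big)=2aXY-X^2Y^2 ,
\]
because $n-3=2(a-1)$. The same computation applies in the other null direction. So, wherever $\lambda>0$,
\begin{equation}\label{eq:key}
\begin{aligned}
\Db\big(\lambda(1-\mu)r^{n-3}X^2\big)&=\lambda(1-\mu)r^{n-3}\big(a^2-(XY-a)^2\big)\le a^2\lambda r^{n-3},\\
D\big(\bar g(1-\mu)r^{n-3}Y^2\big)&=\bar g(1-\mu)r^{n-3}\big(a^2-(XY-a)^2\big)\le a^2\bar g r^{n-3}.
\end{aligned}
\end{equation}

Let $q$ be a point on a regular ray. Integrate the second inequality from the center to $q$ along the outgoing ray. Since $\bar g$ increases with $r$, we get $(1-\mu)Y^2\le A$. Next integrate the first inequality along the ingoing ray, from $q$ to the center. With $t=\log(r(q)/r)$ and $\Db\lambda=\beta\lambda$, this gives
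\begin{equation}\label{eq:Xbound}
\big((1-\mu)X^2\big)(q)\le a^2\int_0^\infty e^{-(n-3)t}\exp\Big(-\int_0^t\beta\Big)\,dt\le A .
\end{equation}

It remains to bound $\mu$. Put $\sigma=1-\mu(q)$. Along the ingoing ray,
\[
\frac d{dt}(1-\mu)=\Db\mu\le(1-\mu)Y^2\le A .
\]
So $1-\mu\le\sigma+At$ and $\beta\ge(\sigma+At)^{-1}-1$. Hence
\[
\exp\Big(-\int_0^t\beta\Big)\le\min\big\{1,\ e^t(1+At/\sigma)^{-1/A}\big\}.
\]
For each $t>0$ the right side tends to $0$ with $\sigma$. By dominated convergence in \eqref{eq:Xbound}, there is $c_0\in(0,\frac12)$ such that $(1-\mu)X^2<1$ at $q$ whenever $\sigma\le c_0$. At such a point
\[
D\mu=(1-\mu)X^2-(n-2)\mu<0 .
\]
On each outgoing ray $\mu$ starts from $0$ at the center, so it cannot reach $1-c_0$ while $v<v_*$. \qed

\section{An \texorpdfstring{$r^p$}{rp}-weighted estimate at the center}\label{sec:rp}

Consider the region bounded by the center, an outgoing ray and a regular ingoing ray. After rescaling lengths and reparametrizing $u$, it becomes, in Bondi coordinates,
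\[
\Delta=\{u\ge0,\ r\ge0,\ u+r\le1\},
\]
with the regular ray given by $r=1-u$. We call this a \emph{normalized triangle}, and we reset $v=r$ on its side $u=0$. Now $\bar g=1$ on the ray $r=1-u$, and $\bar g,\lambda\le1$ in $\Delta$.

Let $E>0$ be any number with $m(0,1)\le E$. Then $m\le E$ in $\Delta$ by (M1). Proposition~\ref{prop:bounds} and \eqref{eq:XY} give
\begin{equation}\label{eq:flux}
\int X^2r^{n-3}\,dr\lesssim E,\qquad \int Y^2r^{n-3}\,|dr|\lesssim E,\qquad\beta\lesssim\min\{1,Er^{2-n}\},
\end{equation}
where the first integral is over any outgoing ray and the second over any ingoing ray.

\begin{proposition}\label{prop:rp}
There is a function $\varpi$, depending only on $n$, with $\varpi(R)\to0$ as $R\to0$, such that in every normalized triangle
\[
\int_0^{1-R}m(u,R)\,du\le\varpi(R)\,E,\qquad0<R<1 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: The potential.} By the wave equation, the form $r^{n-1}(\p_v\phi\,dv-\p_u\phi\,du)$ is closed. Write its primitive vanishing at the center as $r^{n-1}Z$. Then
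\begin{equation}\label{eq:Z}
(D+n-1)Z=X,\qquad(\Db+n-1)Z=Y,\qquad Z(u,r)=\int_0^1X(u,tr)\,t^{n-2}dt .
\end{equation}
By Minkowski's inequality, $\int Z^2r^{n-3}dr\lesssim E$ on outgoing rays. Since $\bar g\,dr\,du=\lambda|\nu|\,du\,dv$ and $\bar g,\lambda\le1$, it follows from \eqref{eq:flux} that
\begin{equation}\label{eq:total}
\iint_\Delta(X^2+Y^2+Z^2)\,r^{n-3}\bar g\,dr\,du\lesssim E .
\end{equation}

\emph{Step 2: The identity.} Let $W>0$, $c_1$ and $c_2$ be continuous, piecewise smooth functions of $r>0$, and define $p(r)$ by $DW=(p-1)W$. Put
\[
F=Wr^{n-2}(X^2-c_1XZ-c_2Z^2),\qquad G=Wr^{n-2}(Y^2-c_1YZ-c_2Z^2).
\]
From \eqref{eq:XY} and \eqref{eq:Z}, the operator $\mathcal L=\Db+p+n-3+\beta$ satisfies
\begin{align*}
\mathcal L(X^2)&=(p-\beta)X^2+2aXY,\\
\mathcal L(XZ)&=XY+aYZ+(p-a-1)XZ,\\
\mathcal L(Z^2)&=2YZ+(p-n-1+\beta)Z^2 .
\end{align*}
The same formulas hold with $(\Db,X,Y)$ replaced by $(D,Y,X)$. Setting $U=\frac12(X+Y)$ and $V=\frac12(X-Y)$, we obtain
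\begin{equation}\label{eq:current}
-\dot F+\p_r\big(\bar g(F+G)\big)=\frac{\bar g}r\big((\Db+\beta)F+(D+\beta)G\big)=2\bar gWr^{n-3}\mathcal B,
\end{equation}
where
\begin{align*}
\mathcal B={}&(p+n-1-c_1-\beta)U^2+(p-n+1+c_1-\beta)V^2\\
&-\big((p-1)c_1+2c_2+Dc_1\big)UZ+\big((n+1-p-\beta)c_2-Dc_2\big)Z^2 .
\end{align*}

\emph{Step 3: Positivity for $1\le p\le n$.} In this range take
\begin{equation}\label{eq:c12}
c_1=n-p,\qquad c_2=\tfrac14(2p-1)(n+1-p).
\end{equation}
If $\beta=Dp=0$, then
\[
\mathcal B=(2p-1)U^2+V^2-\big((p-1)(n-p)+2c_2\big)UZ+(n+1-p)c_2Z^2 .
\]
This form is positive definite, because $0\le(p-1)(n-p)<2c_2$ and $4(2p-1)(n+1-p)c_2=(4c_2)^2$. By compactness of $[1,n]$, there is $\beta_1=\beta_1(n)\in(0,\frac14]$ such that $\mathcal B\gtrsim U^2+V^2$ whenever \eqref{eq:c12} holds and $\beta,|Dp|\le\beta_1$.

\emph{Step 4: The weights.} Let $r_E=E^{1/(n-2)}$. By \eqref{eq:flux}, $\beta\le\beta_0(n)$ everywhere, and $\beta\le\beta_1$ for $r\ge r_1$, where $r_1$ is a fixed large multiple of $r_E$. Fix $0<\eps<1$, normalize $W(r_1)=1$, and choose the weights on $(0,\infty)$ as follows.
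\begin{itemize}
\item For $r\le r_1$, take $p=n+\beta_0$ and $c_1=c_2=0$. Then $\mathcal B\ge U^2+V^2$.
\item For $r_1\le r\le r_2$, take $p=n$ and $c_1=0$. Take $c_2=\eps(r/r_1-1)$ on $[r_1,2r_1]$ and $c_2=\eps(r/2r_1)^{1/4}$ on $[2r_1,r_2]$, where $r_2$ is defined by $c_2(r_2)=\frac14(2n-1)$. Since $2|UZ|\le2U^2+\frac12Z^2$,
\[
\mathcal B\ge\tfrac12(U^2+V^2)+\big(\tfrac14c_2-Dc_2\big)Z^2 .
\]
The last coefficient vanishes on $[2r_1,r_2]$ and is at least $-2\eps$ on $[r_1,2r_1]$.
\item For $r\ge r_2$, take $p=\max\{1,\ n-\beta_1\log(r/r_2)\}$ and use \eqref{eq:c12}.
\end{itemize}
The functions $c_1$ and $c_2$ are continuous, and for some $c=c(n)>0$,
\[
\mathcal B\ge cX^2-2\eps Z^2\mathbf 1_{[r_1,2r_1]} .
\]
The weight $W$ is nondecreasing and satisfies $W\le2^{n-1}$ on $[r_1,2r_1]$. It is constant once $p=1$, so $W\le C_\eps$. For $0<\sigma<1$ and $r\ge\sigma r_E$ we have $W\bar g\ge c_\sigma>0$, with $c_\sigma$ independent of $\eps$ and $E$. For $\bar g$ this follows from $D\bar g=\beta\bar g$ and \eqref{eq:flux}.

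\emph{Step 5: Conclusion.} Let $\chi(r)$ equal $1$ for $r\le R$, vanish for $r\ge\sqrt R$, and be affine in $\log r$ in between. Then $|D\chi|\le2/|\log R|$. Multiply \eqref{eq:current} by $\chi$ and integrate over $0\le u\le1-\sqrt R$. There are no boundary terms at the center or on the ray $r=1-u$. Those on the two outgoing rays are at most $C_\eps\sqrt R\,E$. By \eqref{eq:total},
\[
c_\sigma\int_0^{1-\sqrt R}\!\!\int_{\{\sigma r_E\le r\le R\}}X^2r^{n-3}\,dr\,du\lesssim\Big(\eps+C_\eps\sqrt R+\frac{C_\eps}{|\log R|}\Big)E .
\]
Since $m\le r^{n-2}$, we have $m(u,R)\le\sigma^{n-2}E+\int_{\{\sigma r_E\le r\le R\}}X^2r^{n-3}dr$. The interval $1-\sqrt R\le u\le1-R$ contributes at most $\sqrt R\,E$. Choosing first $\sigma$, then $\eps$, and then $R$ small proves the proposition.
\end{proof}

\section{Decay along rays and proof of Proposition~\ref{prop:blue}}\label{sec:blue}

Fix a ray $v\le v_*$ and let $R(u)=r(u,v)$. In its past we use the coordinates
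\[
\tau=\log\frac v{R(u)}\in[0,\infty),\qquad y=\frac r{R(u)}\in[0,1].
\]
Let $\eta(\tau)=\eta_v(\tau)$ be the value of $\mu$ on the ray, and let $w=\p_y\phi$. We call a time $\tau_0$ \emph{$\eps$-quiet} if
\[
\int_\tau^{\tau_0}\eta\le\eps\,(1+\tau_0-\tau)\qquad\text{for all }0\le\tau\le\tau_0 .
\]
Given a positive $K\ge\|w(0,\cdot)\|_{C^{n+1}[1/2,1]}$, define
\[
\cE(\tau)=K^2e^{-\tau}+\sup_{0\le\tau'\le\tau}e^{\tau'-\tau}\eta(\tau').
\]

\subsection{Higher order estimates near the ray}

\begin{lemma}\label{lem:high}
There are $\eps_1>0$ and $C_1\ge1$, depending only on $n$, such that at every $\eps_1$-quiet time $\tau_0$ of a regular ray,
\[
\|w(\tau_0,\cdot)\|^2_{C^{n+1}[3/4,1]}\le C_1\cE(\tau_0).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: The commuted equation.} Let $b=\bar g/\bar g|_{y=1}$, $B=g/\bar g|_{y=1}$ and $\xi=(D+a)\phi$. Then \eqref{eq:Bondi} becomes $\p_yB=yBw^2$, $y\,\p_yb=(n-2)(B-b)$ and
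\[
\p_\tau\xi+(y-b)\p_y\xi=qw,\qquad q=y\,\p_yb+(a-1)b .
\]
On $\frac12\le y\le1$ we have $\mu\le2^{n-2}\eta$. So by Proposition~\ref{prop:bounds} and \eqref{eq:XY}, on this interval,
\begin{equation}\label{eq:low}
0<b\le1,\qquad B+|w|\lesssim1,\qquad0\le\p_yb\le C_0\eta,\qquad\|w\|_{L^2[1/2,1]}\lesssim\sqrt\eta ,
\end{equation}
with $C_0=C_0(n)$. Let $k=n+1$, and let a subscript $j$ denote $\p_y^j$. Since $\xi_k=yw_k+(a+k)w_{k-1}$,
\begin{equation}\label{eq:comm}
\big(\p_\tau+(y-b)\p_y\big)\xi_k+\Big(k-(k+1)b_1-\frac{(a-1)b}y\Big)\xi_k=\mathcal N,
\end{equation}
where
\[
\mathcal N=-\frac{(a+k)q}y\,w_{k-1}+\sum_{j=2}^k\binom kjb_j\,\xi_{k+1-j}+\sum_{j=1}^k\binom kjq_j\,w_{k-j}.
\]
By \eqref{eq:low}, the coefficient of $\xi_k$ in \eqref{eq:comm} is at least $4-(k+1)C_0\eta$.

By the equations for $b$ and $B$, the functions $b_j$ and $q_j$ are polynomials in $w$ and its derivatives, with bounded coefficients. Each monomial contains in total at most $j-2$ derivatives in the case of $b_j$, and at most $j-1$ in the case of $q_j$. Hence $\mathcal N$ is a sum, with bounded coefficients, of products $w_{i_1}\cdots w_{i_l}$ with $l\ge1$ and $i_1+\dots+i_l\le k-1$. On an interval $I=[1-\omega,1]$ with $\omega\le\frac12$, Lemma~\ref{lem:interp} therefore gives
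\begin{equation}\label{eq:N}
\begin{aligned}
\|w\|_{C^k(I)}&\lesssim\|\xi_k\|_{L^\infty(I)}+\omega^{-k-1}\sqrt\eta,\\
\|\mathcal N\|_{L^\infty(I)}&\le\|\xi_k\|_{L^\infty(I)}+C\omega^{-k-1}\sqrt\eta .
\end{aligned}
\end{equation}

\emph{Step 2: A moving interval.} For $0\le\tau\le\tau_0$ put
\[
\omega(\tau)=\frac14\exp\Big(C_0\int_\tau^{\tau_0}(\eta-\eps_1)\Big),\qquad I_\tau=[1-\omega(\tau),1].
\]
If $C_0\eps_1\le\log2$, quietness gives $\frac14e^{-C_0\eps_1(\tau_0-\tau)}\le\omega\le\frac12$. Also $\omega'/\omega\le1-C_0\eta$. Along a characteristic of \eqref{eq:comm} in $y\ge\frac12$,
\[
\frac d{d\tau}(1-y)=b-y\ge(1-C_0\eta)(1-y).
\]
So $(1-y)/\omega$ is nondecreasing, and backward characteristics stay in the intervals $I_\tau$.

Let $H(\tau)=\|\xi_k\|_{L^\infty(I_\tau)}$. Integrate \eqref{eq:comm} along characteristics, and use \eqref{eq:N} and Gronwall's inequality. This gives
\[
H(\tau_0)\lesssim Ke^{-\int_0^{\tau_0}(3-C\eta)}+\int_0^{\tau_0}e^{-\int_\tau^{\tau_0}(3-C\eta)}\,\omega(\tau)^{-k-1}\sqrt{\eta(\tau)}\,d\tau .
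\]
For $\eps_1$ small, quietness and the lower bound for $\omega$ now imply
\[
H(\tau_0)\lesssim Ke^{-2\tau_0}+\int_0^{\tau_0}e^{-2(\tau_0-\tau)}\sqrt{\eta(\tau)}\,d\tau\lesssim\sqrt{\cE(\tau_0)} .
\]
Since $\omega(\tau_0)=\frac14$, the lemma follows from \eqref{eq:N}.
\end{proof}

\subsection{Comparison with a free wave}

\begin{lemma}\label{lem:decay}
There is $C_2=C_2(n)$ such that for every $L>0$ there is $\eps_L>0$ with the following property. Suppose that in a normalized triangle
\[
m(0,1)\le E\le\eps_L,\qquad\|\p_r\phi(0,\cdot)\|^2_{C^{n+1}[3/4,1]}\le E .
\]
Then $\mu(1-R,R)\le C_2R^2E$ for $e^{-L}\le R\le1$.
\end{lemma}

\begin{proof}
For $R\ge\frac1{16}$ this follows from $m\le E$. As $m$ is monotone along the ray, only finitely many dyadic values of $R$ remain to be checked. So it is enough to fix $R\le\frac1{16}$, take a sequence of such triangles with $E_j\to0$, and prove
\begin{equation}\label{eq:goal}
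\limsup_{j\to\infty}E_j^{-1}m_j(1-R,R)\lesssim R^n .
\end{equation}
We may pass to subsequences freely.

\emph{Step 1: The limit.} Put $\psi_j=E_j^{-1/2}(\phi_j-\phi_j(0,1))$. By \eqref{eq:flux} and the Cauchy--Schwarz inequality along outgoing and ingoing rays, the $\psi_j$ are equicontinuous on $\Delta\cap\{r\ge\rho\}$ for every $\rho>0$. Integrating first along $r=1-u$ and then along an outgoing ray also gives $|\psi_j|\lesssim r^{\frac12-a}$. Hence $\psi_j\to\psi$ uniformly on each set $\Delta\cap\{r\ge\rho\}$. On these sets $\beta_j\to0$ and $\bar g_j,\lambda_j\to1$ uniformly, and $\p_r\psi_j$ is bounded in $L^2$. Thus, in the sense of distributions,
\begin{equation}\label{eq:free}
(D+a)\dot\psi=(D+2a)\p_r\psi,\qquad|\psi|\lesssim r^{\frac12-a}.
\end{equation}
We may also assume that $\psi_j(0,\cdot)$ converges in $C^{n+1}[\frac34,1]$. The limit has norm $\lesssim1$ there.

\emph{Step 2: The limit is Lipschitz in $r$ near the tip.} We use Appendix~\ref{app:P}. Both sides of the equation in \eqref{eq:free} have weight at least $-\frac12-a>-2a$. We may therefore apply $\Gamma(D+2a)/\Gamma(D+a+1)$, and find that $f=P(D)\psi$ satisfies $\dot f=\p_rf$. For $-a<\alpha<\frac12-a$, the function $r^{-\alpha}\psi$ is continuous on $\Delta$, so $f$ is continuous in $u$ as a distribution in $r$. Hence $f(u,r)=f(0,u+r)$.

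The operator $P(D)$ has order $a<n$, and its kernel is smooth off the diagonal. It follows that $\|f(0,\cdot)\|_{C^1[7/8,1]}\lesssim1$. By \eqref{eq:Pinv},
\[
|\p_r\psi(u,r)|\lesssim1\qquad\text{for }u\ge\tfrac78 .
\]

\emph{Step 3: Convergence of the derivatives.} By \eqref{eq:null}, $\Psi_j=r^a\psi_j$ satisfies
\[
\p_u(\lambda_j\p_r\Psi_j)=-a(a-1+\beta_j)\lambda_j\bar g_j\,r^{-2}\Psi_j .
\]
The ingoing rays through $\Delta\cap\{u\ge\frac78,\ r\ge\rho\}$, followed into the past, stay in $r\ge\rho$ and converge uniformly to the lines $u+r=\text{const}$. For large $j$ they meet $u=0$ in $[\frac34,1]$. The right side above converges uniformly along these rays, and so do the initial values. Therefore $\p_r\psi_j\to\p_r\psi$ uniformly on $\Delta\cap\{u\ge\frac78,\ r\ge\rho\}$.

\emph{Step 4: Conclusion.} For $\rho<R$ and $1-2R\le u\le1-R$,
\[
m_j(1-R,R)\le m_j(u,1-u)\le m_j(u,\rho)+E_j\int_\rho^{1-u}r^{n-1}(\p_r\psi_j)^2dr .
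\]
Average in $u$. By Proposition~\ref{prop:rp} and Steps 2 and 3, the left side of \eqref{eq:goal} is at most $\varpi(\rho)/R+C(n)R^n$. Now let $\rho\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:blue}}

\emph{Step 1: Iteration along a regular ray.} Let $C_3=1+C_1C_2$ and choose $L$ with $C_3\le e^{L/2}$. Then choose $\eps_2>0$ with $C_1\eps_2\le\eps_L$ and $C_3\eps_2\le\eps_1$. Suppose that, for a regular ray,
\begin{equation}\label{eq:start}
\tau_0\text{ is $\eps_1$-quiet}\qquad\text{and}\qquad\cE(\tau_0)\le\eps_2 .
\end{equation}
Normalize the triangle whose outer corner is the point $\tau_0$ of the ray. By Lemma~\ref{lem:high}, Lemma~\ref{lem:decay} applies with $E=C_1\cE(\tau_0)$. For $0\le t\le L$ it gives
\[
\eta(\tau_0+t)\le C_1C_2e^{-2t}\cE(\tau_0)\le\eps_1,\qquad\text{and so}\qquad\cE(\tau_0+t)\le C_3e^{-t}\cE(\tau_0).
\]
Thus all times in $[\tau_0,\tau_0+L]$ are $\eps_1$-quiet, and \eqref{eq:start} holds again at $\tau_0+L$. By induction, every $\tau\ge\tau_0$ is $\eps_1$-quiet and $\cE(\tau)\lesssim e^{-(\tau-\tau_0)/2}$. Lemma~\ref{lem:high} then shows that, on the ray,
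\begin{equation}\label{eq:holder}
|D^j\phi|\lesssim e^{-(\tau-\tau_0)/4},\qquad1\le j\le n,\quad\tau\ge\tau_0 .
\end{equation}

\emph{Step 2: Finding a quiet time.} Let $v_*<\infty$, and fix one value of $K$ that works for all rays $v\le v_*$. Let $\eps\le\min\{\eps_1,\frac12\}$ be a small constant depending only on $n$. We claim that
\begin{equation}\label{eq:claim}
\liminf_{\tau\to\infty}\frac1\tau\int_0^\tau\eta_{v_*}\ge\frac\eps2 .
\end{equation}
If not, $\int_0^\tau(\eta_{v_*}-\frac\eps2)$ is unbounded below, so it equals its running minimum at arbitrarily large times $\tau_0$. At such a time, $\int_\tau^{\tau_0}\eta_{v_*}\le\frac\eps2(\tau_0-\tau)$ for all $\tau\le\tau_0$. As $v\uparrow v_*$, we have $\eta_v\to\eta_{v_*}$ uniformly on $[0,\tau_0]$. So $\tau_0$ is $\eps$-quiet for all $v$ in some interval $[v_1,v_*)$ with $v_1>0$.

Since $m$ decreases along each of these rays, for $1\le\tau\le\tau_0$ we have
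\[
\eta_v(\tau)\le e^{n-2}\int_{\tau-1}^\tau\eta_v\lesssim\eps\,(2+\tau_0-\tau).
\]
Therefore $\cE(\tau_0)\le(K^2+e)e^{-\tau_0}+C(n)\eps$. Taking $\eps$ small and then $\tau_0$ large, we obtain \eqref{eq:start} for all $v\in[v_1,v_*)$.

\emph{Step 3: The contradiction.} By \eqref{eq:holder}, on the set $\{v_1\le v<v_*,\ r\le ve^{-\tau_0}\}$ we have
\[
|D^j\phi|\le Cr^{1/4},\qquad1\le j\le n,
\]
where $C$ depends on the solution. The rest of $\cQ\cap\{v<v_*\}$ has compact closure in $\cQ\cap\{\lambda>0\}$, where the solution is smooth. So this bound holds on all of $\cQ\cap\{v\le v_*\}$, with a larger $C$. Apply Proposition~\ref{prop:stab}(2) at a point of the last ray whose radius $R$ satisfies $CR^{1/4}\le\eps_0$. It shows that the last ray is regular, which is false. This proves \eqref{eq:claim}.

Finally, $\beta\ge2\eta_{v_*}$ on the last ray. So $\lambda=\exp(-\int_0^\tau\beta)\le e^{-\eps\tau/2}$ for large $\tau$, and the proposition holds with $\gamma=\eps/2$. \qed

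\section{The blueshift instability and proof of Proposition~\ref{prop:rigid}}\label{sec:inst}

The two solutions coincide for $v<v_*$, and by continuity for $v=v_*$. Since $\lambda\to0$ along this ray, it is the last ray of both. By (M3) and Lemma~\ref{lem:ext}, both exist, with $\lambda>0$, on $[0,u_*)\times[v_*,\infty)$.

Write $R(u)=r(u,v_*)$ and $\lambda_*(u)=\lambda(u,v_*)$. Reparametrize $u$ so that $R=v_*-u$, that is, $\bar g=1$ on the last ray. Let $c=c(n)>0$ be small. For $0<h<cv_*$ we work in the strip
\[
\mathcal S=\{v_*\le v\le v_*+h,\ \ R\ge h/c\},\qquad\text{where}\quad\eps:=\frac hR\le c .
\]
Let $\|\cdot\|$ denote the root mean square over $v\in[v_*,v_*+h]$ at fixed $u$.

\emph{Step 1: Bounds for each solution.} Let $d=r(u,v)-R(u)$. By (M1), $d$ is nonincreasing in $u$, and $d\le h$. Integrating the first inequality in \eqref{eq:key} along an ingoing ray gives, for $u'>u$,
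\[
\p_vm(u,v)\le\p_vm(u',v)+A\,(\lambda r^{n-3})(u,v).
\]
Integrate this in $v$ from $v_*$. Since $m(u',v)<r(u',v)^{n-2}\le(R(u')+d(u,v))^{n-2}$, letting $R(u')\to0$ yields
\begin{equation}\label{eq:strip}
0\le m(u,v)-m(u,v_*)\le(A+1)\,d\,r^{n-3}.
\end{equation}
In $\mathcal S$ it follows that $\mu(u,v)=\mu(u,v_*)+O(\eps)$. For $c$ small, Proposition~\ref{prop:bounds} gives $\mu\le1-\frac12c_0$, and hence $\beta(u,v)=\beta(u,v_*)+O(\eps)$. Now
\begin{equation}\label{eq:logs}
\log\bar g=\int_{v_*}^v\frac{\beta\lambda}r\,dv',\qquad\log\lambda=-\int_0^u\frac{\beta\bar g}r\,du',\qquad\int_0^u\frac{\eps}R\,du'\le\eps(u).
\end{equation}
So $\bar g=1+O(\eps)$ and $\lambda=(1+O(\eps))\lambda_*$. In particular $d\lesssim h\lambda_*$ and $\kappa\lesssim\lambda_*$. Since $\theta^2=\kappa\,\p_vm$, \eqref{eq:strip} gives the first of the bounds
\begin{equation}\label{eq:theta}
\|\theta\|\lesssim\lambda_*R^{a-1},\qquad|\zeta|\lesssim R^{a-1}.
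\end{equation}
The second holds on the last ray by Proposition~\ref{prop:bounds}, and then in $\mathcal S$ by the equation for $\p_v\zeta$.

\emph{Step 2: Bounds for the difference.} Let $[F]$ be the difference of the values of a quantity $F$ for the two solutions at the same point $(u,v)$. Put
\[
S=\sup_{R(u)\ge h/c}\|[\theta](u)\|,\qquad\Lambda(u)=\sup_{v_*\le v\le v_*+h}|[\log\lambda]|,\qquad J=\Lambda+R^{1-a}S .
\]
All differences vanish at $v=v_*$. We integrate the equations in the $v$-direction, using Step 1 and $\lambda_*\le1$. First, $|[r]|\lesssim\eps R\Lambda$. Next, $\p_vm=(1-\mu)\theta^2/\lambda$ and \eqref{eq:theta} give
\[
|[m]|\lesssim hR^{2a-2}\big(\sup\nolimits_v|[\mu]|+\Lambda\big)+hR^{a-1}S=\eps R^{n-2}\big(\sup\nolimits_v|[\mu]|+J\big).
\]
As $|[\mu]|\lesssim R^{2-n}|[m]|+R^{-1}|[r]|$, for $c$ small we get $|[\mu]|+|[\beta]|\lesssim\eps J$. The first formula in \eqref{eq:logs} and the equation $\p_v\zeta=a\bar g\theta/r$ then give
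\[
|[\bar g]|\lesssim\eps J,\qquad|[\zeta]|\lesssim\eps R^{a-1}J .
\]

Now we integrate in the $u$-direction. By the second formula in \eqref{eq:logs},
\[
\Lambda(u)\lesssim\int_0^u\frac\eps R\,\big(\Lambda+R^{1-a}S\big)\,du'.
\]
The function $R^{1-a}$ increases with $u$. So Gronwall's inequality and the last bound in \eqref{eq:logs} give $\Lambda\lesssim\eps R^{1-a}S$. Hence $J\lesssim R^{1-a}S$ and $|[\zeta]|\lesssim\eps S$. Finally, $\p_u\theta=-a\lambda\zeta/r$ gives
\[
\big|[\theta](u,v)-[\theta](0,v)\big|\lesssim\int_0^u\big(|[\zeta]|+R^{a-1}\Lambda\big)\frac{du'}R\lesssim cS .
\]

\emph{Step 3: Conclusion.} For $c$ small, the last estimate gives first $S\le2\|[\theta](0)\|$, and then $\|[\theta](0)\|\le2\|[\theta](u)\|$ throughout the strip. Choose $u$ with $R(u)=h/c$. By \eqref{eq:theta} and Proposition~\ref{prop:blue},
\[
\|[\theta](0)\|\lesssim\lambda_*R^{a-1}\le Ch^{a-1+\gamma}.
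\]
Since $[\theta](0,v)=v^a(\tilde\phi_0'-\phi_0')(v)$, the proposition follows. It holds for all $h<cv_*$, with a constant that depends only on $\phi_0|_{[0,v_*]}$. \qed

\appendix

\section{Weighted H\"older spaces and the transported variable}\label{app:P}

Fix $R>0$. For $\sigma,\alpha\in\R$, let $\cC^\sigma_\alpha$ be the space of distributions $F$ on $(0,R)$ such that $e^{-\alpha x}F(e^x)$ is the restriction to $x<\log R$ of an element of the Zygmund space $C_*^\sigma(\R)=B^\sigma_{\infty,\infty}(\R)$. It carries the quotient norm, and we call $\alpha$ the \emph{weight}. For non-integer $\sigma>0$, $C^\sigma_*$ is the usual H\"older space. In the variable $x$ we have $D=\p_x$.

Let $q(z)=\Gamma(z+c)/\Gamma(z+c')$ and $\alpha>-c$. By Stirling's formula, $q$ is holomorphic and of polynomial growth in $\operatorname{Re}z\ge\alpha$, and $q(\alpha+i\,\cdot)$ is a symbol of order $c-c'$. So $q(D)$ is convolution in $x$ with a kernel that does not depend on $\alpha$, is supported in $x\ge0$, and is smooth for $x>0$. Thus $q(D)F$ on $(0,R)$ depends only on $F$ on $(0,R)$, and
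\[
q(D):\cC_\alpha^{\sigma+c-c'}\to\cC^\sigma_\alpha
\]
is bounded. Moreover $q(D)r^z=q(z)r^z$, $\p_rq(D)=q(D+1)\p_r$ and $q(D)\,r=r\,q(D+1)$. We use
\[
P(z)=\frac{\Gamma(z+2a)}{\Gamma(z+a)},\qquad\text{which satisfies}\qquad(z+a)P(z+1)=(z+2a)P(z).
\]
For $\alpha>-a$, the operator $P(D):\cC^{\sigma+a}_\alpha\to\cC^\sigma_\alpha$ is an isomorphism. By the Beta integral, its inverse is
\begin{equation}\label{eq:Pinv}
P(D)^{-1}f(r)=\frac1{\Gamma(a)}\int_0^1f(tr)\,t^{a-1}(1-t)^{a-1}dt .
\end{equation}

From now on $0<\delta\le\frac14$ and $s=a+\delta$. Constants in the appendices may depend on $\delta$, on $k$ and on an upper bound for $R$. Let
\[
\cH=\R\oplus\cC^s_\delta .
\]
This is a Banach algebra that contains $C^s[0,R]$ continuously, and $r\cH\subset\cC^s_{2\delta}$. Since $\R\oplus\cC^\delta_\delta=C^\delta[0,R]$, the operator $P(D+k):\cH\to C^\delta[0,R]$ is an isomorphism for each $k\ge0$. By the commutation rule with $\p_r$, both $P(D)$ and its inverse preserve $C^\infty[0,R]$.

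\begin{lemma}\label{lem:KP}
For $k\ge0$, we have $\|[P(D+k),b]F\|_{\cC^\delta_{3\delta}}\lesssim\|b\|_{\cC^s_{2\delta}}\|F\|_{\cC^{s-1}_\delta}$.
\end{lemma}

\begin{proof}
Write $b=r^{2\delta}b_0$ and $F=r^\delta F_0$, and extend $b_0$ and $F_0$ to the whole $x$-line. With $Q=P(D+k+3\delta)$,
\[
r^{-3\delta}[P(D+k),b]F=[Q,b_0]F_0+b_0\big(Q-P(D+k+\delta)\big)F_0 .
\]
The last operator has order $a-1$, so the last term is bounded in $C^\delta$ as required. For the first term we use the Kato--Ponce estimate for a Fourier multiplier of order $a>0$:
\[
\|[Q,b_0]F_0\|_{C^\delta_*}\lesssim\|b_0\|_{W^{1,\infty}}\|F_0\|_{C_*^{a-1+\delta}}+\|b_0\|_{C_*^{a+\delta}}\|F_0\|_{L^\infty}.
\]
It follows from Bony's decomposition \cite[Chapter 2]{BCD11}. The commutator of $Q$ with the paraproduct $T_{b_0}$ gives the first term on the right. The other paraproducts and the remainders give the second, because $QF_0\in C_*^{-a}$ and $\delta>0$. Since $s>1$, the lemma follows.
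\end{proof}

\section{Local existence and proof of Proposition~\ref{prop:stab}}\label{app:local}

\subsection{The transport equation}
We have $\log g=D^{-1}(D\phi)^2$ and $\bar g=(n-2)(D+n-2)^{-1}g\ge1$. Hence the maps
\begin{equation}\label{eq:metric}
\phi\mapsto g-1\in\cC^s_{2\delta},\qquad\phi\mapsto\bar g-1\in\cC^{s+1}_{2\delta}
\end{equation}
are Lipschitz on bounded subsets of $\cH$. Put $f=P(D)\phi$. Applying $P(D)(D+a)^{-1}$ shows that the wave equation in \eqref{eq:Bondi} is equivalent to $\dot f=P(D+1)(\bar g\,\p_r\phi)$. In this appendix a subscript $k$ denotes $\p_r^k$, so $f_k=P(D+k)\phi_k$. Differentiating $k$ times gives
\begin{equation}\label{eq:transport}
\dot f_k-\bar g\,\p_rf_k=\frac{N_k}r,\qquad N_k=[P(D+k),\bar g]D\phi_k+\sum_{j=1}^k\binom kjP(D+k)\big(r\bar g_j\phi_{k+1-j}\big).
\end{equation}
For $k=0$ we write $N[\phi]=[P(D),\bar g]D\phi$. By Lemma~\ref{lem:KP} and \eqref{eq:metric}, the map $\phi\mapsto N[\phi]\in\cC^\delta_{2\delta}$ is Lipschitz on bounded subsets of $\cH$. For $k\ge1$, if the derivatives of $\phi$ of order less than $k$ are bounded in $\cH$, then
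\begin{equation}\label{eq:tame}
\|N_k\|_{\cC^\delta_{2\delta}}\le C\,(1+\|\phi_k\|_\cH).
\end{equation}
Indeed, Lemma~\ref{lem:KP} handles the commutator, and for $j=1$ we have $r\bar g_1=D\bar g\in\cC^s_{2\delta}$. For $j\ge2$ we have $\bar g_j=(n-2)(D+n-2+j)^{-1}g_j$. Here $g_j=\p_r^{j-1}(rg\phi_1^2)$ is a polynomial in $r,g,\phi_1,\dots,\phi_j$ that is affine in $\phi_j$. We conclude using $r\cH\subset\cC^s_{2\delta}$.

Call a domain $\{0\le u\le T,\ 0\le r\le R(u)\}$ \emph{admissible} if $R>0$ and $R'\le-\bar g(u,R)$. Backward ingoing rays stay in such a domain. Norms at time $u$ are taken on $(0,R(u))$.

\begin{lemma}\label{lem:transport}
On an admissible domain, let $\bar g\ge1$ be smooth with $|\p_r\bar g|\le Br^{2\delta-1}$. If $F$ is smooth and $\dot F-\bar g\,\p_rF=N/r$, then
\[
\|F(u)\|_{C^\delta}\le e^{CBu^{2\delta}}\Big(\|F(0)\|_{C^\delta}+C\int_0^u(u-u')^{\delta-1}\|N(u')\|_{\cC^\delta_{2\delta}}\,du'\Big).
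\]
\end{lemma}

\begin{proof}
A characteristic through a point at time $u$ has $r\ge u-u'$ at time $u'<u$. So the distance between two such characteristics changes by at most a factor $e^{CBu^{2\delta}}$. For $r_1<r_2$,
\[
\Big|\frac{N(r_1)}{r_1}\Big|\lesssim r_1^{\delta-1}\|N\|_{\cC^\delta_{2\delta}},\qquad\Big|\frac{N(r_1)}{r_1}-\frac{N(r_2)}{r_2}\Big|\lesssim r_1^{\delta-1}(r_2-r_1)^\delta\|N\|_{\cC^\delta_{2\delta}},
\]
as one sees by treating $r_2\le2r_1$ and $r_2>2r_1$ separately. Integrate along the characteristics.
\end{proof}

\subsection{Local theory}
We combine Lemma~\ref{lem:transport} with Gronwall's inequality for the integrable kernel $(u-u')^{\delta-1}$.

\emph{Higher derivatives.} Suppose that a smooth solution is bounded in $\cH$ on an admissible domain. By \eqref{eq:tame} and induction, all $\phi_k$ are bounded in $\cH$. The equation then bounds all $u$-derivatives as well.

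\emph{Differences.} Two smooth solutions $\phi,\tilde\phi$ satisfy
\[
(\tilde f-f)^{\displaystyle\cdot}-\tilde{\bar g}\,\p_r(\tilde f-f)=r^{-1}\big(N[\tilde\phi]-N[\phi]+(\tilde{\bar g}-\bar g)Df\big).
\]
So on a domain that is admissible for $\tilde\phi$,
\begin{equation}\label{eq:diff}
\|(\tilde\phi-\phi)(u)\|_\cH\le C\|(\tilde\phi-\phi)(0)\|_\cH .
\end{equation}
The constant depends on $\phi$, on the domain and on a bound for $\tilde\phi$ in $\cH$, but not on higher derivatives of $\tilde\phi$. In particular, smooth solutions are unique.

\emph{Existence.} Given smooth data on $[0,R_0]$, let $\phi^{(0)}$ equal the data for all $u$. Define $f^{(i+1)}$ by solving \eqref{eq:transport} for $k=0$, with $\bar g$ and $N$ computed from $\phi^{(i)}$, and put $\phi^{(i+1)}=P(D)^{-1}f^{(i+1)}$. The iterates are smooth. Take $R(u)=R_0-c'u$, with $c'$ large and then $T$ small. Lemma~\ref{lem:transport} bounds the iterates uniformly in $\cH$, and the domain is admissible for all of them. The proof of \eqref{eq:tame} bounds each of their derivatives uniformly in $i$ on the same domain. The estimate for differences then shows that they converge to a smooth solution.

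\emph{Continuation.} A solution that is bounded in $\cH$ for $u<u_1$ on an admissible domain extends smoothly to $u=u_1$. We extend its values at $u=u_1$ smoothly to a larger interval, solve again, and restrict. The solution thus continues past $u_1$.

\subsection{Proof of Proposition~\ref{prop:stab}}
We prove (1) under the weaker assumption that the data converge in $\cH$ on $(0,v_2)$. Choose a time $T$ after the ray $v_1$ of $\phi$ has reached the center and before the ray $v_2$ has. Let $R'=-\bar g(u,R)-\eps$ with $R(0)=v_2$. For small $\eps>0$, this curve is positive on $[0,T]$ and stays strictly outside the ray $v_1$.

The domain it bounds is admissible for every solution that is close enough to $\phi$ in $\cH$. By \eqref{eq:diff}, the continuation criterion and a continuity argument, the solutions with data $\phi_{0,j}$ exist on the whole domain for large $j$. They converge to $\phi$ in $\cH$, uniformly in $u$. By \eqref{eq:metric}, their coefficients $g$ and $\bar g$ converge uniformly, and so do their rays $v_1$. Since $\bar g\ge1$, these rays reach the center before time $T$. The convergence of the other quantities follows from
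\[
\nu=-\bar g,\qquad m=r^{n-2}(1-\bar g/g),\qquad\zeta=a\int_0^r\bar g\,\rho^{a-1}\p_r\phi\,d\rho .
\]

For (2), take $\delta=\frac14$, rescale to $R=1$, and subtract $\phi(u,0)$ from $\phi$. By continuity, the hypothesis holds with $2\eps_0$ on $[0,1+h]$ for some $h\in(0,1)$. Seeley's extension operator gives a smooth function on $[0,3]$ that agrees with $\phi(u,\cdot)$ on $[0,1+h]$ and has norm $\lesssim\eps_0$ in $\cH$. Apply the statement just proved to the zero solution, with $v_1=2$ and $v_2=3$. For small $\eps_0$, the rays starting from $r\le2$ are regular for the extended data. By uniqueness in the domain of dependence, the rays starting from $r<1+h$ are regular for the original solution. \qed

\section{An interpolation inequality}

\begin{lemma}\label{lem:interp}
Let $I$ be an interval of length $\omega\le1$, and let $w\in C^k(I)$ with $|w|\le B$. Let $\Pi=w^{(i_1)}\cdots w^{(i_l)}$, where $l\ge1$ and $i_1+\dots+i_l\le k-1$. Then for every $\eps>0$,
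\[
\|\Pi\|_{L^\infty(I)}\le\eps\|w^{(k)}\|_{L^\infty(I)}+C(\eps,k,l,B)\,\omega^{-k-1}\|w\|_{L^2(I)} .
\]
\end{lemma}

\begin{proof}
Put $M_0=\|w\|_{L^\infty}$ and $M_k=\|w^{(k)}\|_{L^\infty}+\omega^{-k}M_0$. The Landau--Kolmogorov inequality gives $\|w^{(i)}\|_{L^\infty}\le CM_0^{1-i/k}M_k^{i/k}$. Since $M_0\le\min\{B,M_k\}$,
\[
\|\Pi\|_{L^\infty}\le CM_0^{1/k}M_k^{1-1/k}\le\tfrac\eps2\|w^{(k)}\|_{L^\infty}+C_\eps\,\omega^{-k}M_0 .
\]
Taylor's formula on subintervals of length $t\le\omega$ gives $M_0\le Ct^k\|w^{(k)}\|_{L^\infty}+Ct^{-1/2}\|w\|_{L^2}$. Take $t$ to be a sufficiently small multiple of $\omega$.
\end{proof}

\begin{thebibliography}{WAG23}

\bibitem[AT24]{AT24} X. An and H. K. Tan, \emph{A proof of weak cosmic censorship conjecture for the spherically symmetric Einstein--Maxwell--charged scalar field system}, arXiv:2402.16250.

\bibitem[AAG18]{AAG18} Y. Angelopoulos, S. Aretakis and D. Gajic, \emph{A vector field approach to almost-sharp decay for the wave equation on spherically symmetric, stationary spacetimes}, Ann. PDE \textbf{4} (2018), no. 15.

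\bibitem[BCD11]{BCD11} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem[Chr86]{Chr86} D. Christodoulou, \emph{The problem of a self-gravitating scalar field}, Comm. Math. Phys. \textbf{105} (1986), 337--361.

\bibitem[Chr91]{Chr91} D. Christodoulou, \emph{The formation of black holes and singularities in spherically symmetric gravitational collapse}, Comm. Pure Appl. Math. \textbf{44} (1991), 339--373.

\bibitem[Chr93]{Chr93} D. Christodoulou, \emph{Bounded variation solutions of the spherically symmetric Einstein-scalar field equations}, Comm. Pure Appl. Math. \textbf{46} (1993), 1131--1220.

\bibitem[Chr94]{Chr94} D. Christodoulou, \emph{Examples of naked singularity formation in the gravitational collapse of a scalar field}, Ann. of Math. \textbf{140} (1994), 607--653.

\bibitem[Chr99a]{Chr99a} D. Christodoulou, \emph{The instability of naked singularities in the gravitational collapse of a scalar field}, Ann. of Math. \textbf{149} (1999), 183--217.

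\bibitem[Chr99b]{Chr99b} D. Christodoulou, \emph{On the global initial value problem and the issue of singularities}, Classical Quantum Gravity \textbf{16} (1999), A23--A35.

\bibitem[Cic26]{Cic26} S. Cicortas, \emph{Weak cosmic censorship for the circularly symmetric Einstein-scalar field system in $2+1$ dimensions}, arXiv:2605.19143.

\bibitem[Daf05]{Daf05} M. Dafermos, \emph{Spherically symmetric spacetimes with a trapped surface}, Classical Quantum Gravity \textbf{22} (2005), 2221--2232.

\bibitem[DR10]{DR10} M. Dafermos and I. Rodnianski, \emph{A new physical-space approach to decay for the wave equation with applications to black hole spacetimes}, XVIth International Congress on Mathematical Physics, World Scientific, 2010, 421--432.

\bibitem[FKT16]{FKT16} P. Figueras, M. Kunesch and S. Tunyasuvunakool, \emph{End point of black ring instabilities and the weak cosmic censorship conjecture}, Phys. Rev. Lett. \textbf{116} (2016), 071102.

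\bibitem[GCD99]{GCD99} D. Garfinkle, C. Cutler and G. C. Duncan, \emph{Choptuik scaling in six dimensions}, Phys. Rev. D \textbf{60} (1999), 104007; arXiv:gr-qc/9908044.

\bibitem[LM05]{LM05} P. Langfelder and R. B. Mann, \emph{A note on spherically symmetric naked singularities in general dimension}, Classical Quantum Gravity \textbf{22} (2005); arXiv:gr-qc/0412087.

\bibitem[LL26]{LL26} J. Li and T. Li, \emph{Interior gravitational perturbations to naked singularities of a scalar field}, arXiv:2609.15107.

\bibitem[LL18]{LL18} J. Liu and J. Li, \emph{A robust proof of the instability of naked singularities of a scalar field in spherical symmetry}, Comm. Math. Phys. \textbf{363} (2018), 561--578.

\bibitem[Pen69]{Pen69} R. Penrose, \emph{Gravitational collapse: the role of general relativity}, Riv. Nuovo Cimento \textbf{1} (1969), 252--276.

\bibitem[SZ26]{SZ26} J. Singh and W. Zheng, \emph{Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations II: linearized stability}, arXiv:2605.16095.

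\bibitem[SO05]{SO05} E. Sorkin and Y. Oren, \emph{On Choptuik's scaling in higher dimensions}, arXiv:hep-th/0502034.

\bibitem[Tan24]{Tan24} N. Tang, \emph{Stability of the catenoid for the hyperbolic vanishing mean curvature equation in $4$ spatial dimensions}, arXiv preprint, 2024.

\bibitem[WAG23]{WAG23} M. P. Wijayanto, F. T. Akbar and B. E. Gunara, \emph{Global existence and completeness of classical solutions in higher dimensional Einstein--Klein--Gordon system}, arXiv:2304.09449.

\bibitem[Zhe26]{Zhe26} W. Zheng, \emph{Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations I: main results}, arXiv:2605.16235.

\end{thebibliography}

\end{document}
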